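\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{prob}{Problem}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\h}{\mathrm{h}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Connectedness of the Kontsevich--Soibelman skeleton]{Connectedness of the Kontsevich--Soibelman skeleton in every residue characteristic}
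\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the K\"ahler norm of a volume form on a smooth projective Calabi--Yau variety has connected superlevel sets, and that its local maxima are global, over any non-trivially valued non-archimedean field.

It follows that the Kontsevich--Soibelman skeleton of a semistable Calabi--Yau degeneration is connected in every dimension, in mixed as well as equal characteristic. In residue characteristic zero this is a theorem of Musta\c{t}\u{a} and Nicaise. We also obtain a Koll\'ar--Shokurov theorem for semistable schemes.

In place of vanishing theorems we use the multilinearity of Wronskians, which makes the K\"ahler norm behave well along geodesics of norms on a section ring.
\end{abstract}

\maketitle

\section{Introduction}

\textbf{Context---skeleta of Calabi--Yau varieties.}
Let $X$ be a Calabi--Yau variety over a discretely valued field, with volume form $\omega$. Kontsevich and Soibelman \cite[\S6.6]{KS06} singled out a subset of the Berkovich space $X^\an$, the \emph{skeleton}, where $\omega$ is largest. Given a semistable model, it is the part of the dual complex spanned by those components of the special fibre along which $\omega$ has the smallest order \cite{MN15}. Temkin \cite{Tem16} defined a K\"ahler norm $\|\omega\|$ on $X^\an$ over any non-archimedean field. Its maximality locus is a version of the skeleton which needs no model.

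In residue characteristic zero, Musta\c{t}\u{a} and Nicaise \cite{MN15} deduced from Koll\'ar's torsion-freeness theorem that the skeleton is connected. Using the minimal model program, Nicaise and Xu showed that it is a deformation retract of $X^\an$ \cite{NX16a}, and that it contains every maximal face on which the weight of $\omega$ is constant \cite{NX16b}.

In residue characteristic $p$ the relevant vanishing theorems fail, and the minimal model program has been established in low dimension, see for example \cite{BMP23, TY23, HW23}. Curves are treated in \cite{BN16}, and a connectedness principle for threefolds of characteristic $p>5$ in \cite{FW24}. To our knowledge, connectedness of the skeleton in arbitrary dimension was open, even for semistable degenerations over $\ZZ_p$.

\textbf{Main result.}
Let $K$ be a complete, non-trivially valued non-archimedean field, and $X$ a smooth projective geometrically connected $K$-variety of dimension $n\geq 1$. We write $\|\cdot\|$ for Temkin's geometric K\"ahler norm, recalled in Section~\ref{sec:kahler}.

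\begin{theo}[cf.\ Thm.~\ref{theo:main}] \label{theo:CY}
Suppose that $\omega$ is a nowhere vanishing section of $\omega_X^{\otimes \ell}$ for some $\ell\geq 1$.
\begin{enumerate}
\item Every non-empty set $\{x\in X^\an : \|\omega\|_x\geq r\}$ is compact and connected. In particular, the maximality locus of $\|\omega\|$ is connected.
\item Every local maximum of $\|\omega\|$ on $X^\an$ is a global maximum.
\end{enumerate}
\end{theo}

The proof works whenever $-K_X$ is semiample, so it also covers Fano varieties. On models it gives a statement in which Berkovich spaces do not appear.

\begin{theo}[cf.\ Section~\ref{sec:models}] \label{theo:models}
Let $A$ be a complete discrete valuation ring with algebraically closed residue field, and $\cX$ a projective strictly semistable $A$-scheme with geometrically connected generic fibre. Let $E_j$ be the components of the special fibre, and $B=\sum b_jE_j$ a $\QQ$-divisor such that $-(K_{\cX/A}+B)$ is semiample. Let $\beta$ be the function on the dual complex which is affine on each face and equals $b_j$ at the vertex $E_j$.
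\begin{enumerate}
\item For every $c\leq\max b_j$, the set $\{\beta\geq c\}$ and the divisor $\bigcup_{b_j\geq c}E_j$ are connected.
\item Every local maximum of $\beta$ is a global maximum.
\end{enumerate}
In particular, if the generic fibre has torsion canonical bundle, then its Kontsevich--Soibelman skeleton is connected, and contains every maximal face of the dual complex on which the weight function is constant.
\end{theo}

Neither theorem restricts the dimension, the characteristic or the residue characteristic. We do not prove that the skeleton is a deformation retract. Also, on a model with wild multiplicities the weight function of \cite{MN15} differs from the K\"ahler norm by a ramification term \cite{Tem16}, and we make no claim about the weight function in that case.

\textbf{The problem---convexity without vanishing.}
A point of $X^\an$ defines a multiplicative seminorm on the section ring of an ample line bundle, and two norms on this ring can be joined by a geodesic \cite{BE21, Reb22}. In characteristic zero, Xu and Zhuang \cite{XZ21} and Blum, Liu, Xu and Zhuang \cite{BLXZ23} proved convexity of log canonical thresholds along geodesics of filtrations. These are algebraic counterparts of Berndtsson's theorem \cite{Bern15}, and the proofs rest on the theory of multiplier ideals. The norms in the interior of a geodesic are in general neither multiplicative nor finitely generated, so there is no model to compute on.

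\begin{prob}
Express the inequality $\|\omega\|_x\geq r$ as a condition on norms which is preserved along geodesics, and which passes from a norm to the points that it is built from.
\end{prob}

The inequality says that Jacobians are bounded by their arguments. This condition is multilinear, so it is preserved along geodesics. But to get back to points one has to replace a norm $N$ by its homogenisation $N^\h(h)=\lim N(h^j)^{1/j}$. This is a form of integral closure, and in residue characteristic $p$ bounded derivations need not stay bounded on integral closures.

\textbf{The solution---Wronskians.}
We bound the Wronskians of all orders at once. They are still multilinear, and they are bounded at points by a theorem of Gabber and Ramero. The Wronskian of the monomials of degree $k$ in $h_0,\dots,h_n$ is a power of the Jacobian of $h_0,\dots,h_n$. It has about $k^n$ arguments, while the exponent is about $k^{n+1}$. So the bounded loss incurred in each argument disappears in the limit.

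\begin{lemm}[See Lemma~\ref{lemm:homog}]
If all Wronskians are bounded for $N$, then Jacobians are bounded for $N^\h$, with the same constant.
\end{lemm}

A geodesic between two parts of a superlevel set is therefore built from points of that set. It remains to see that it cannot jump from one part to the other. We show that a geodesic gains volume at order $t$ in time $t$, whereas a jump could only contribute at order $t^2$.

\textbf{Outline.}
Section~\ref{sec:kahler} recalls the K\"ahler norm and bounds Hasse derivatives. Section~\ref{sec:graded} collects facts about graded seminorms. Section~\ref{sec:wronsk} is about Wronskians, and Section~\ref{sec:geod} about geodesics. Section~\ref{sec:conn} contains the main theorem (Theorem~\ref{theo:main}), and Section~\ref{sec:models} the deduction of Theorem~\ref{theo:models}. Two lemmas of a familiar kind are proved in Appendices A and B, in the generality that we need.

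\textbf{Convention.}
We write $C$ for the completed algebraic closure of $K$. Its value group is dense in $\RR_{>0}$. The space $X^\an$ is the Galois quotient of $X_C^\an$, and the geometric K\"ahler norm is by definition computed on $X_C^\an$. So it suffices to prove Theorem~\ref{theo:CY} over $C$, and \emph{from now on $X$ is a smooth connected projective $C$-variety} of dimension $n \geq 1$. We write:
\begin{description}
\item[$F$] for the function field of $X$. A point of $X^\an$ is \emph{birational} if it lies over the generic point, that is, if it is an absolute value on $F$.
\item[$dy$] for $dy_1\wedge\dots\wedge dy_n$, where $y\in F^n$. If $dy\neq 0$, then $y$ is a separating transcendence basis, and $\partial^\alpha$ denotes the associated Hasse derivatives.
\item[$R_m$] for $H^0(X,L^{m})$, where $L$ is a fixed very ample line bundle and $m\geq 1$.
\item[$\Theta$] for a fixed finite set of non-zero sections of $\omega_X^{-\ell}$ without common zeros.
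\end{description}
All seminorms are ultrametric, and logarithms are to base $2$.

\section{The K\"ahler norm} \label{sec:kahler}

For a section $\omega$ of $\omega_X^{\ell}$ and a birational point $x$, the K\"ahler norm is
\[ \|\omega\|_x=\inf_{dy\neq 0}\ \bigl|\omega/(dy)^{\ell}\bigr|_x\prod_i|y_i|_x^{\ell}. \]
It is zero at all other points. Temkin defines it using the completed residue field, and shows that a dense subfield such as $F$ gives the same result \cite[\S\S5--6]{Tem16}. We use only the formula, in the following dual form.

\begin{defi}
For a birational point $x$ put
\[ \Phi(x)=\sup_{\theta\in\Theta,\ dy\neq 0}\ \frac{|\theta\cdot(dy)^{\ell}|_x^{1/\ell}}{\prod_i|y_i|_x}\ \in(0,\infty], \]
and put $\Phi(x)=\infty$ at all other points. For $0<r<\infty$ let $\Sigma_r=\{\Phi\leq r\}\subseteq X^\an$.
\end{defi}

If $\omega$ vanishes nowhere and $\Theta=\{\omega^{-1}\}$, then $\|\omega\|=\Phi^{-\ell}$.

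The points with $\Phi<\infty$ are dense. Indeed closed points are dense, and at the Gauss point of a small polydisc around a closed point, the coordinate derivations are bounded operators on $F$.

\begin{theo}[{\cite[Thm.~6.5.20]{GR03}}] \label{theo:GR}
Let $V$ be the valuation ring of a valued extension of an algebraically closed valued field $C$, and $C^\circ$ the valuation ring of $C$. Then $\Omega_{V/C^\circ}$ is a torsion-free $V$-module.
\end{theo}

\begin{lemm} \label{lemm:taylor}
Suppose that $\Phi(x)<\infty$ and $\epsilon>0$. Then there is $y\in F^n$ with $dy\neq0$ and $|y_i|_x\leq 1$, such that
\[ |\partial^\alpha f|_x\leq(1+\epsilon)^{|\alpha|}|f|_x\qquad\text{for all }f\in F,\ \alpha\in\NN^n. \]
\end{lemm}

\begin{proof}
Let $V\subseteq F$ be the valuation ring of $x$. Choose $b\in C$ with $|b|<1$ and $|b|^{-2}\leq 1+\epsilon$. For $\theta \in \Theta$, the numbers $|\theta\cdot(dy)^\ell|_x$ with $y\in V^n$ are bounded. Taking $y\in V^n$ close to the supremum, we get $dy \neq 0$ and $b\cdot dy'/dy\in V$ for all $y'\in V^n$. By Cramer's rule $b\,df\in\sum V\,dy_i$ in $\Omega_{F/C}$ for every $f\in V$. By Theorem~\ref{theo:GR} the same holds in $\Omega_{V/C^\circ}$. In terms of the diagonal ideal $I\subseteq V\otimes_{C^\circ}V$, this says that
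\begin{equation} \label{equa:diag}
bI\subseteq\sum_i V\cdot(1\otimes y_i-y_i\otimes 1)+I^2.
\end{equation}

Consider the ring homomorphism
\[ \tau: V\otimes_{C^\circ}V\to F[[T_1,\dots,T_n]];\qquad a\otimes f\mapsto a\sum_\alpha(\partial^\alpha f)T^\alpha. \]
It sends $1\otimes y_i-y_i\otimes1$ to $T_i$, and $I$ into $\ft=(T_1,\dots,T_n)$. Let $\Lambda$ be the $V$-module of series $\sum_{\alpha\neq0}c_\alpha T^\alpha$ with $|c_\alpha|_x\leq|b|^{1-2|\alpha|}$. Then $T_i\in b\Lambda$ and $\Lambda\cdot\Lambda\subseteq b\Lambda$.

If $\tau(I)\subseteq\Lambda+\ft^j$ for some $j\geq1$, then $\tau(I^2)\subseteq b\Lambda+\ft^{j+1}$, so $\tau(I)\subseteq\Lambda+\ft^{j+1}$ by \eqref{equa:diag}. By induction $\tau(I)\subseteq\Lambda$. Applied to $1\otimes f-f\otimes 1$, this gives $|\partial^\alpha f|_x\leq(1+\epsilon)^{|\alpha|}$ for $f\in V$. The claim follows by scaling $f$ by elements of $C$.
\end{proof}

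\section{Graded seminorms} \label{sec:graded}

\begin{defi}
A \emph{graded seminorm} $N$ consists of a $C$-vector space seminorm on each $R_m$, such that $N(hh')\leq N(h)N(h')$. It is \emph{multiplicative} if equality always holds, and \emph{homogeneous} if $N(h^j)=N(h)^j$ for all $h$ and $j$. Its \emph{homogenisation} is $N^\h(h)=\lim_jN(h^j)^{1/j}$. For $\lambda>0$, we write $\lambda^\bullet N$ for the graded seminorm which is $\lambda^mN$ on $R_m$.
\end{defi}

As for any spectral seminorm, $N^\h$ is a homogeneous graded seminorm and $N^\h\leq N$.

A non-zero multiplicative graded seminorm $v$ determines a point $x\in X^\an$, by $|h/s^m|_x=v(h)/v(s)^m$ for $h \in R_m$ and any $s\in R_1$ with $v(s)\neq0$. We call $v$ a \emph{lift} of $x$. Every point has a lift, unique up to replacing $v$ by $\lambda^\bullet v$, and $v$ is a norm if and only if $x$ is birational. The following inequality of Izumi type is proved in Appendix A.

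\begin{lemm} \label{lemm:izumi}
Let $v$ be a lift of a point with $\Phi<\infty$, and $v'$ a lift of any point. Then $v'\leq\lambda^\bullet v$ for some $\lambda$.
\end{lemm}

A norm $N$ on a finite dimensional $C$-vector space $H$ induces a norm on $\det H$, namely $\det N(\delta)=\inf\prod N(e_i)$, where the infimum is over all decompositions $\delta=e_1\wedge\dots\wedge e_{\dim H}$. We put
\[ [N':N]=\log(\det N'/\det N), \]
and write $[N':N]_m$ for the value on $R_m$ when $N, N'$ are graded norms. We use the following facts from \cite[\S\S1--2]{BE21}. The determinant is monotone in $N$, is multiplicative in short exact sequences, and commutes with ground field extension. If a basis is orthogonal for $N$, then it computes the infimum. Given two norms $N_0,N_1$ and $\epsilon>0$, there is a basis with
\begin{equation} \label{equa:basis}
N_j\Bigl(\sum c_ie_i\Bigr)\geq(1-\epsilon)\max_i|c_i|N_j(e_i)\qquad(j=0,1).
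\end{equation}
In particular, if $N\leq N'$ and $U\subseteq H$ is a subspace, then
\begin{align}
[N':N]&\geq\dim U\cdot\log\lambda &&\text{if $N'\geq\lambda N$ on $U$}, \label{equa:lower}\\
[N':N]&\leq\codim U\cdot\log\lambda &&\text{if $N'\leq\lambda N$ on $H$ and $N'=N$ on $U$}. \label{equa:upper}
\end{align}

Homogenisation does not change the leading term of the determinant. This is proved in Appendix B; compare \cite{BJ21} for trivially valued fields.

\begin{lemm} \label{lemm:volume}
Let $v$ be a lift of a point with $\Phi<\infty$, and $N$ a graded norm with $v\leq N\leq\lambda^\bullet v$ for some $\lambda$. Then $[N:N^\h]_m=o(m^{n+1})$.
\end{lemm}

\section{Wronskians} \label{sec:wronsk}

For $k\geq1$ put
\[ d=d_k=\binom{n+k}{n},\qquad w=w_k=\binom{n+k}{n+1},\qquad\text{so that}\quad(n+1)w=kd. \]
The bundle of principal parts of order $k$ of $L^m$ has a filtration with graded pieces $\Sym^j\Omega_X\otimes L^m$, for $0\leq j\leq k$. So it has rank $d$ and determinant $L^{md}\otimes\omega_X^{w}$. The determinant of the $k$-jets of $d$ sections is a $C$-multilinear map
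\[ W_k: R_m^{\,d}\to H^0(X,L^{md}\otimes\omega_X^{w}), \]
the \emph{Wronskian}. For any $y\in F^n$ with $dy\neq0$ and any non-zero $s\in R_m$,
\begin{equation} \label{equa:wronsk}
W_k(f_1,\dots,f_d)=\det\bigl(\partial^\alpha(f_j/s)\bigr)_{|\alpha|\leq k,\ 1\leq j\leq d}\cdot s^d(dy)^w.
\end{equation}
We call $J=W_1$ the \emph{Jacobian}. If $h_0\neq0$ and $y_i=h_i/h_0$, then $J(h_0,\dots,h_n)=h_0^{n+1}dy$. In particular,
\begin{equation} \label{equa:twist}
J(gh_0,\dots,gh_n)=g^{n+1}J(h_0,\dots,h_n).
\end{equation}

\begin{defi}
Let $r>0$. We consider two conditions on a graded seminorm $N$.
\begin{enumerate}
\item[($\mathrm J_r$)] For all $\theta\in\Theta$, all $m$ and all $h_0,\dots,h_n\in R_m$,
\[ N\bigl(\theta\cdot J(h_0,\dots,h_n)^\ell\bigr)\leq r^\ell\prod_iN(h_i)^\ell. \]
\item[($\mathrm W_r$)] For all $\theta\in\Theta$, all $k$ such that $\ell$ divides $w=w_k$, all $m$ and all $f_1,\dots,f_d\in R_m$,
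\[ N\bigl(\theta^{w/\ell}\cdot W_k(f_1,\dots,f_d)\bigr)\leq r^w\prod_jN(f_j). \]
\end{enumerate}
\end{defi}

Note that $\ell$ divides $w_k$ whenever $\ell\cdot(n+1)!$ divides $k$.

\begin{lemm} \label{lemm:homog}
If $N$ satisfies $(\mathrm W_r)$, then $N^\h$ satisfies $(\mathrm J_r)$.
\end{lemm}

\begin{proof}
Let $h_0,\dots,h_n\in R_m$ with $J=J(h_0,\dots,h_n)\neq0$, and put $y_i=h_i/h_0$. Then $dy\neq0$. Apply \eqref{equa:wronsk}, with $s=h_0^k$, to the $d$ monomials $h^\gamma\in R_{km}$ of degree $k$ in $h_0,\dots,h_n$. The matrix $(\partial^\alpha y^{\alpha'})_{|\alpha|,|\alpha'|\leq k}$ is unitriangular, so
\[ W_k\bigl((h^\gamma)_{|\gamma|=k}\bigr)=\pm h_0^{kd}(dy)^w=\pm J^w. \]

Fix numbers $\mu_i>N^\h(h_i)$. There is $\kappa\geq1$ such that $N(h_i^j)\leq\kappa\mu_i^j$ for all $i$ and $j\geq1$. Hence $N(h^\gamma)\leq\kappa^{n+1}\mu^\gamma$. The product of all the monomials is $(h_0\cdots h_n)^w$, so $(\mathrm W_r)$ gives
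\[ N\bigl((\theta J^\ell)^{w/\ell}\bigr)\leq r^w\,\kappa^{(n+1)d}\prod_i\mu_i^w. \]
Raise this to the power $\ell/w$ and let $k\to\infty$. Since $d/w=(n+1)/k$ tends to zero, we obtain $N^\h(\theta J^\ell)\leq r^\ell\prod\mu_i^\ell$.
\end{proof}

\begin{prop} \label{prop:points}
Let $v$ be a lift of $x\in X^\an$. The following are equivalent.
\begin{enumerate}
\item $x\in\Sigma_r$.
\item $v$ satisfies $(\mathrm W_r)$.
\item $v$ satisfies $(\mathrm J_r)$.
\end{enumerate}
In particular, $\Sigma_r$ is compact.
\end{prop}

\begin{proof}
(1) $\Rightarrow$ (2). Use \eqref{equa:wronsk} with the $y$ of Lemma~\ref{lemm:taylor}. We have $|\theta\cdot(dy)^\ell|_x\leq r^\ell$, and the determinant has absolute value at most $(1+\epsilon)^{kd}\prod|f_j/s|_x$. Now let $\epsilon\to0$.

(2) $\Rightarrow$ (3). This is Lemma~\ref{lemm:homog}, since $v^\h=v$.

(3) $\Rightarrow$ (1). Suppose that $x$ lies over a non-generic point $\xi\in X$. As $C$ is perfect, $\m_\xi/\m_\xi^2$ injects into $\Omega_X\otimes k(\xi)$. So there are $y_1\in\m_\xi$ and $y_2,\dots,y_n\in\OO_{X,\xi}$ such that $dy$ generates $\omega_X$ at $\xi$. Write $y_i=h_i/h_0$ with $h_0(\xi)\neq0$, and choose $\theta \in \Theta$ with $\theta(\xi)\neq0$. Then the left side of $(\mathrm J_r)$ is non-zero and the right side is zero. So $x$ is birational. Every $y\in F^n$ has the form $(h_i/h_0)_i$, so $(\mathrm J_r)$ now says exactly that $\Phi(x)\leq r$.

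Finally, (3) is a closed condition on $x$, and $X^\an$ is compact.
\end{proof}

The next proposition recovers a homogeneous seminorm from points. The argument is Berkovich's \cite[Thms.~1.2.1, 1.3.1]{Ber90}, keeping track of $(\mathrm J_r)$.

\begin{prop} \label{prop:peak}
Let $N$ be a homogeneous graded seminorm satisfying $(\mathrm J_r)$, and $g\in R_m$ with $N(g)>0$. Then some point of $\Sigma_r$ has a lift $v$ with $v\leq N$ and $v(g)=N(g)$.
\end{prop}

\begin{proof}
Let $M$ be a homogeneous graded seminorm satisfying $(\mathrm J_r)$. For $f$ with $M(f)>0$, define the decreasing limit
\[ M_f(h)=\lim_{j\to\infty}M(f^jh)/M(f)^j. \]
Then $M_f\leq M$ is a homogeneous graded seminorm, with $M_f(f)=M(f)$ and $M_f(fh)=M(f)M_f(h)$. It satisfies $(\mathrm J_r)$: apply $(\mathrm J_r)$ for $M$ to $f^jh_0,\dots,f^jh_n$ and use \eqref{equa:twist}.

Consider the set of homogeneous graded seminorms $M\leq N$ which satisfy $(\mathrm J_r)$, $M(g)=N(g)$, and $M(gh)=N(g)M(h)$ for all $h$. It contains $N_g$, and is closed under infima of chains. So it has a minimal element $v$. If $v(f)>0$, then $v_f$ belongs to the same set, so $v_f=v$, and $v(fh)=v(f)v(h)$ for all $h$. Hence $v$ is multiplicative. It lifts a point of $\Sigma_r$ by Proposition~\ref{prop:points}.
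\end{proof}

\section{Geodesics} \label{sec:geod}

\begin{defi}
Let $N_0\leq N_1$ be graded norms. For $0<t<1$ and $h\in R_m$ put
\[ N_t(h)=\inf\Bigl\{\max_jN_0(h_j)^{1-t}N_1(h_j)^t\ :\ h=\textstyle\sum_jh_j,\ h_j\in R_m\Bigr\}, \]
where the sums are finite.
\end{defi}

\begin{prop} \label{prop:geod}
Suppose that $N_0$ satisfies $(\mathrm W_{r_0})$ and $N_1$ satisfies $(\mathrm W_{r_1})$. Put $r_t=r_0^{1-t}r_1^t$.
\begin{enumerate}
\item $N_t$ is a graded norm, and $N_0\leq N_t\leq N_0^{1-t}N_1^t$.
\item $[N_t:N_0]_m\geq t\,[N_1:N_0]_m$.
\item $N_t^\h(h)$ is the maximum of $v(h)$ over all lifts $v\leq N_t^\h$ of points of $\Sigma_{r_t}$, whenever $N_t^\h(h)>0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Submultiplicativity follows by multiplying decompositions. The lower bound holds because $N_0(h)\leq\max N_0(h_j)$ and $N_0\leq N_1$. The trivial decomposition gives the upper bound.

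(2) Take a basis of $R_m$ as in \eqref{equa:basis}, and let $N'$ be the norm for which it is orthogonal with $N'(e_i)=N_0(e_i)^{1-t}N_1(e_i)^t$. Then $N_0^{1-t}N_1^t\geq(1-\epsilon)N'$. As $N'$ is a norm, it follows that $N_t\geq(1-\epsilon)N'$. Also $\det N'\geq(\det N_0)^{1-t}(\det N_1)^t$. Let $\epsilon\to0$.

(3) Given $f_1,\dots,f_d\in R_m$, choose a decomposition of each and expand $\theta^{w/\ell}W_k(f_1,\dots,f_d)$ by multilinearity. Each term has the form $g=\theta^{w/\ell}W_k(f'_1,\dots,f'_d)$, where $f'_j$ is a summand of $f_j$. The two hypotheses give
\[ N_0(g)^{1-t}N_1(g)^t\leq r_t^w\prod_jN_0(f'_j)^{1-t}N_1(f'_j)^t. \]
So $N_t$ satisfies $(\mathrm W_{r_t})$. Now apply Lemma~\ref{lemm:homog} and Proposition~\ref{prop:peak}.
\end{proof}

\section{Connectedness} \label{sec:conn}

\begin{theo} \label{theo:main}
Let $X$ be a smooth connected projective $C$-variety, and $\Theta$ a finite set of sections of $\omega_X^{-\ell}$ without common zeros.
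\begin{enumerate}
\item Every non-empty $\Sigma_r$ is compact and connected.
\item Every local minimum of $\Phi$ on $X^\an$ is a global minimum.
\end{enumerate}
\end{theo}

Theorem~\ref{theo:CY} is the case $\Theta=\{\omega^{-1}\}$.

\begin{proof}[Proof of (1)]
Compactness is in Proposition~\ref{prop:points}. Suppose that $\Sigma_r=Z_0\sqcup Z_1$, with $Z_0$ and $Z_1$ compact and non-empty. We will construct a geodesic $N_t$, and constants $c,c'>0$, such that for each small $t>0$
\begin{align*}
c\,t\,m^{n+1}&\leq[N_t:N_0]_m &&\text{Step 3}\\
&=[N_t^\h:N_0]_m+o(m^{n+1}) &&\text{Lemma~\ref{lemm:volume}}\\
&\leq c'\,t^2m^{n+1}+o(m^{n+1}) &&\text{Step 4}
\end{align*}
as $m\to\infty$. This is impossible for $t<c/c'$.

\emph{Step 1. Separating sections.} Consider the functions on $\Sigma_r$ of the form
\[ \psi=\log\max_i|a_i|-\log\max_j|b_j|, \]
where $(a_i)$ and $(b_j)$ are finite families of non-zero sections in the same $R_D$. They are continuous, because all points of $\Sigma_r$ are birational. They are closed under sums, negatives, $\max$ and $\min$, and include $\log|f|$ for $f\in F^\times$. Since $|C^\times|$ is dense, for $x\in Z_0$ and $x'\in Z_1$ there is $f$ with $|f|_x>1>|f|_{x'}$. Using compactness of $Z_1$ and then of $Z_0$, we find $\psi$ which is positive on $Z_0$ and negative on $Z_1$. After passing to a multiple, $\psi\leq-1$ on $Z_1$. So for lifts $v$ we have
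\begin{equation} \label{equa:sep}
\max_jv(b_j)\leq\max_iv(a_i)\ \text{ over }Z_0,\qquad\max_iv(a_i)\leq\tfrac12\max_jv(b_j)\ \text{ over }Z_1.
\end{equation}

\emph{Step 2. The geodesic.} Let $N_1$ be a lift of a point of $Z_1$, and put
\[ N_0=\sup\{v\ :\ v\text{ is a lift of a point of }Z_0,\text{ and }v\leq N_1\}. \]
By Lemma~\ref{lemm:izumi}, applied in both directions, a point of $Z_0$ has a lift $v_0$ such that $v_0\leq N_1\leq(2^{\mu})^\bullet v_0$ for some $\mu>0$. So $N_0$ is a homogeneous graded norm, and $v_0\leq N_0\leq N_1$. Both $N_0$ and $N_1$ satisfy $(\mathrm W_r)$, by Proposition~\ref{prop:points} and because $(\mathrm W_r)$ passes to suprema. Let $N_t$ be the geodesic. Proposition~\ref{prop:geod}(1) gives
\begin{equation} \label{equa:sandwich}
N_0\leq N_t^\h\leq N_t\leq N_1,\qquad N_t\leq2^{\mu tm}N_0\ \text{ on }R_m.
\end{equation}
In particular Lemma~\ref{lemm:volume} applies to $N_t$.

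\emph{Step 3. The lower bound.} By \eqref{equa:sep},
\[ \max_jN_0(b_j)\leq\max_iN_0(a_i)\leq\max_iN_1(a_i)\leq\tfrac12\max_jN_1(b_j). \]
So $N_0(g)\leq\frac12N_1(g)$ for some non-zero $g\in R_D$. Since $N_1$ is multiplicative, $N_1\geq2^kN_0$ on the subspace $g^kR_{m-kD}\subseteq R_m$. Take $k=\lfloor m/2D\rfloor$. By \eqref{equa:lower} there is $c>0$ with $[N_1:N_0]_m\geq c\,m^{n+1}$ for large $m$. By Proposition~\ref{prop:geod}(2), $[N_t:N_0]_m\geq c\,t\,m^{n+1}$.

\emph{Step 4. The upper bound.} Introduce variables $S_i,T_j$, and put $a=\sum a_iS_i$ and $b=\sum b_jT_j$. Extend each graded seminorm to $R_m\otimes C[S,T]$ by taking the maximum over the coefficients. This commutes with suprema. By Gauss's lemma, multiplicative seminorms stay multiplicative. So \eqref{equa:sep} reads $v(b)\leq v(a)$ over $Z_0$, and $v(a)\leq\frac12v(b)$ over $Z_1$.

Let $t<1/(2\mu D)$, let $m$ be large, and put $k=\lceil\mu tm\rceil$. We claim that
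\begin{equation} \label{equa:claim}
N_t^\h(a^kh)=N_0(a^kh)\qquad\text{for all }h\in R_{m-kD}\otimes C[S,T].
\end{equation}
By \eqref{equa:sandwich} and Proposition~\ref{prop:geod}(3), it suffices to show $v(a^kh)\leq N_0(a^kh)$ for every lift $v\leq N_t^\h$ of a point of $\Sigma_r$. If the point is in $Z_0$, then $v\leq N_1$, so $v\leq N_0$ by the definition of $N_0$. If the point is in $Z_1$, then
\[ v(a^kh)\leq2^{-k}v(b^kh)\leq2^{\mu tm-k}N_0(b^kh)\leq N_0(b^kh)\leq N_0(a^kh). \]
The second inequality is \eqref{equa:sandwich}. The last holds because $N_0$ is a supremum of lifts of points of $Z_0$. This proves \eqref{equa:claim}.

Let $C'$ be the completion of $C(S,T)$ for the Gauss norm. By homogeneity and continuity, \eqref{equa:claim} says that the ground field extensions of $N_t^\h$ and $N_0$ agree on the subspace $a^k(R_{m-kD}\otimes C')$ of $R_m\otimes C'$. Its codimension is
\[ \dim R_m-\dim R_{m-kD}\leq c''\,t\,m^n+O(m^{n-1}), \]
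with $c''$ independent of $t$. So \eqref{equa:upper} and \eqref{equa:sandwich} give
\[ [N_t^\h:N_0]_m\leq\mu c''\,t^2m^{n+1}+O(m^n). \qedhere \]
\end{proof}

\begin{proof}[Proof of (2)]
Let $x_0$ be a local minimum and $r_0=\Phi(x_0)$. Then $r_0<\infty$, as points with $\Phi<\infty$ are dense. Suppose that $r_1=\Phi(x_1)<r_0$ for some $x_1$. By Lemma~\ref{lemm:izumi} there are lifts $N_0,N_1$ of $x_0,x_1$ with $N_0\leq N_1\leq(2^\mu)^\bullet N_0$. Let $N_t$ be the geodesic.

Let $U$ be a neighbourhood of $x_0$. There are non-zero $g_0,\dots,g_q\in R_D$ such that $U$ contains every birational point at which all the $|g_i/g_0|$ are close enough to their values at $x_0$. Put $g=g_0\cdots g_q$. By Proposition~\ref{prop:geod}, some $x_t\in\Sigma_{r_t}$ has a lift $v$ with
\[ v(g_i)\leq2^{\mu tD}N_0(g_i)\quad\text{for all }i,\qquad v(g)=N_t^\h(g)\geq N_0(g). \]
As $v$ and $N_0$ are multiplicative, it follows that $v(g_i)\geq2^{-q\mu tD}N_0(g_i)$ for all $i$. So $x_t\in U$ for small $t$. But $\Phi(x_t)\leq r_t<r_0$. Since $U$ was arbitrary, this is a contradiction.
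\end{proof}

\section{Semistable models} \label{sec:models}

We keep the notation of Theorem~\ref{theo:models}, and let $\pi$ be a uniformiser of $A$. Let $X$ be the base change of $\cX$ to the completed algebraic closure $C$ of the fraction field. Strict semistability means that $\cX$ is covered by open subschemes which are \'etale over
\[ \Spec A[t_0,\dots,t_s,t_{s+1}^{\pm1},\dots,t_n^{\pm1}]/(t_0\cdots t_s-\pi). \]
On such a chart $\omega_{\cX/A}$ is generated by $\eta=d\log t_1\wedge\dots\wedge d\log t_n$.

By \cite[\S\S4--5]{Ber99}, the dual complex $\Delta$ embeds in $X^\an$, and there is a continuous retraction $\rho:X^\an\to\Delta$. Suppose that $x$ reduces to a point of the chart. Then the barycentric coordinates $\lambda_j$ of $\rho(x)$ are given by $|t_j|_x=|\pi|^{\lambda_j}$, for $0\leq j\leq s$. If $x\in\Delta$, then $x$ is birational, and its restriction to $C(t_1,\dots,t_n)$ is a Gauss norm of some polyradius.

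Choose $\ell$ such that $\ell B$ is integral and $\omega_{\cX/A}^{-\ell}(-\ell B)$ is globally generated. Let $\Theta$ be a finite set of non-zero generators.

\begin{lemm} \label{lemm:model}
We have $\Phi(x)\geq|\pi|^{\beta(\rho(x))}$ for all $x\in X^\an$, with equality if $x\in\Delta$.
\end{lemm}

\begin{proof}
We may assume that $x$ is birational. Choose a chart around its reduction. There, the functions $\theta\cdot\eta^\ell$ are regular multiples of a local equation of $\ell B$, and one of them is a unit multiple near the reduction. So
\[ \max_{\theta \in \Theta}|\theta\cdot\eta^\ell|_x^{1/\ell}=|\pi|^{\beta(\rho(x))}. \]
Taking $y=(t_1,\dots,t_n)$ in the definition of $\Phi$ gives the inequality.

Now let $x\in\Delta$, and let $V\subseteq F$ and $V_0\subseteq C(t_1,\dots,t_n)$ be the valuation rings of $x$. Pulling the chart back to $\Spec V_0$ gives an \'etale $V_0$-scheme. Its local ring at the centre of $V$ is a valuation ring of $F$ \cite[Tag 0ASJ]{Stacks} dominated by $V$, so it equals $V$. The derivations $t_i\partial/\partial t_i$ preserve $V_0$, hence also $V$. By scaling, they do not increase $|\cdot|_x$. So $|dy/\eta|_x\leq\prod|y_i|_x$ for all $y$, which gives equality.
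\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:models}]
(1) By Lemma~\ref{lemm:model}, $\{\beta\geq c\}=\rho(\Sigma_r)$ for $r=|\pi|^c$. This is connected by Theorem~\ref{theo:main}(1).

Suppose that $\{j:b_j\geq c\}=I\sqcup I'$, where no $E_j$ with $j\in I$ meets an $E_{j'}$ with $j'\in I'$. The open stars of the vertices in $I$, and of those in $I'$, form two disjoint open sets which cover $\{\beta\geq c\}$. So $I$ or $I'$ is empty. Hence $\bigcup_{b_j\geq c}E_j$ is connected.

(2) By Lemma~\ref{lemm:model} and continuity of $\rho$, a local maximum of $\beta$ on $\Delta$ is a local minimum of $\Phi$ on $X^\an$. Apply Theorem~\ref{theo:main}(2).

Finally, let $\omega$ be a nowhere vanishing $\ell$-canonical form on the generic fibre, and take $B=-\dv_{\cX}(\omega)/\ell$. Then $K_{\cX/A}+B\sim_\QQ0$. On $\Delta$, the weight function of $\omega$ is $-\ell\beta$ up to a constant, and the Kontsevich--Soibelman skeleton is the locus where it is minimal \cite[Thm.~4.5.5]{MN15}. This locus is connected by (1). If $\beta$ is constant on a maximal face, then the interior points of that face are local maxima. So the face lies in the skeleton by (2).
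\end{proof}

\section{Appendix A. The Izumi inequality}

\begin{proof}[Proof of Lemma~\ref{lemm:izumi}]
Let $x,x'$ be the points lifted by $v,v'$. We may assume that $x\neq x'$. Over some complete algebraically closed extension $C'$ of $C$, they are the images of points $P\neq P'$ in $X(C')$.

Take $y$ as in Lemma~\ref{lemm:taylor} for $x$, with $\epsilon=1$, and a non-zero $s\in R_1$. Let $U\subseteq X$ be a non-empty affine open on which $y$ is \'etale and $s$ does not vanish. Then $P\in U(C')$, as $x$ is birational. Some neighbourhood $\DD$ of $P$ in $U_{C'}^\an$ is mapped isomorphically by $y$ onto a closed polydisc of radius at most $\frac12$ centred at $y(P)$. On $\DD$, a function $f\in\OO(U)$ equals $\sum(\partial^\alpha f)(P)\,(y-y(P))^\alpha$. Hence
\begin{equation} \label{equa:disc}
\sup_{\DD}|f|\leq|f|_x\qquad\text{for all }f\in\OO(U).
\end{equation}

Let $Y$ be the normalisation of an irreducible curve in $X_{C'}$ through $P$ and $P'$, and lift these two points to $Y$. Choose a non-constant rational function $u$ on $Y$ whose only pole is $P$. Choose a section $\sigma$ of $L^{-1}$ over the affine curve $Y\setminus\{P\}$ with $\sigma(P')\neq0$. For large $\kappa$, the set $\{|u|\geq\kappa\}\subseteq Y^\an$ maps into $\DD$, and $|u(P')|\leq\kappa$.

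The affinoid $\{|u|\leq\kappa\}$ is finite and flat over a disc, so its Shilov boundary lies in $\{|u|=\kappa\}$. For $h\in R_m$, the function $h\sigma^m$ is regular on this affinoid. So \eqref{equa:disc}, applied to $h/s^m$, gives
\[ |(h\sigma^m)(P')|\leq\Bigl(\sup_{|u|=\kappa}|s\sigma|\Bigr)^m|h/s^m|_x. \]
The left side defines a lift of $x'$, and the right side is $\lambda^mv(h)$ for a constant $\lambda$.
\end{proof}

\section{Appendix B. Determinants and homogenisation}

We use the Chebyshev transform of Witt Nystr\"om \cite{WN14}, as Chen and Maclean \cite{CM15} do in the non-archimedean setting.

\begin{proof}[Proof of Lemma~\ref{lemm:volume}]
Choose a closed point $o\in X$, local coordinates $z$ at $o$, and $s\in R_1$ with $s(o)\neq0$. For non-zero $h\in R_m$, let $\nu(h)\in\NN^n$ be the lexicographically smallest exponent in the expansion of $h/s^m$. The pairs $(m,\nu(h))$ form a semigroup $\Gamma$ which generates $\ZZ^{n+1}$. The closure $Q$ of the set of all $\nu(h)/m$ is a compact convex body \cite[\S\S1--2]{LM09}.

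For a graded norm $M$ and $(m,\alpha)\in\Gamma$, put
\[ G_M(m,\alpha)=\log\inf\{M(h)\ :\ h\in R_m,\ h/s^m=z^\alpha+\text{higher terms}\}. \]
This function is subadditive. The subspaces $\{\nu\geq\alpha\}$ form a complete flag in $R_m$, so
\begin{equation} \label{equa:sum}
[N:N^\h]_m=\sum_{(m,\alpha)\in\Gamma}\bigl(G_N(m,\alpha)-G_{N^\h}(m,\alpha)\bigr).
\end{equation}
Since $v\leq N^\h\leq N\leq\lambda^\bullet v$, each term lies between $0$ and $m\log\lambda$.

At the Gauss point of a small polydisc of radius $\epsilon$ around $o$, we have $|h/s^m|\geq\epsilon^{|\alpha|}$ for every $h$ in the infimum. So by Lemma~\ref{lemm:izumi}, $G_N$ is bounded below by a linear function. Witt Nystr\"om's theorem on subadditive functions on semigroups \cite[\S3]{WN14} now says the following. There is a convex, hence continuous, function $\chi$ on the interior $Q^\circ$, such that $G_N(m_j,\alpha_j)/m_j\to\chi(\xi)$ for every sequence in $\Gamma$ with $m_j\to\infty$ and $\alpha_j/m_j\to\xi\in Q^\circ$.

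If $h$ occurs in the infimum for $(m,\alpha)$, then $h^j$ occurs in the infimum for $(jm,j\alpha)$. So for $\alpha/m\in Q^\circ$,
\[ G_{N^\h}(m,\alpha)\geq\lim_jG_N(jm,j\alpha)/j=m\,\chi(\alpha/m). \]
It follows that the terms of \eqref{equa:sum} are $o(m)$, uniformly for $\alpha/m$ in any compact convex $Q'\subseteq Q^\circ$. There are $O(m^n)$ terms in all. Those with $\alpha/m\notin Q'$ number at most $(\operatorname{vol}(Q\setminus Q')+o(1))\,m^n$. Letting $Q'$ exhaust $Q^\circ$ proves the lemma.
\end{proof}

\end{document}
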